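\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\QS}{QS}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Mob}{\mbox{\rm M\"ob}}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Sc}{\mathbb S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}

\begin{document}

\title[Uniformization of geodesic currents]
{Uniformization of geodesic currents and fixed point theorems on Teichm\"uller spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
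We prove that a geodesic current on the disk that is comparable to the Liouville current on boxes determines a unique point of the universal Teichm\"uller space. This gives a barycenter that is equivariant under all quasisymmetric homeomorphisms. We deduce that, for any hyperbolic Riemann surface, a countable group of mapping classes with a bounded orbit in the asymptotic Teichm\"uller space has a fixed point, and that uniformly quasisymmetric cocycles are cohomologous to M\"obius cocycles. The comparison behind the uniqueness also proves Mess's conjecture that a globally hyperbolic anti-de Sitter manifold is determined by its bending laminations.
\end{abstract}

\maketitle

\section{Introduction}\label{1}

The group $\QS$ of quasisymmetric self-homeomorphisms of the circle $\Sc$ acts isometrically on the universal Teichm\"uller space $T=\Mob(\Sc)\backslash\QS$. A fixed point of a subgroup $G$ is the same as a conjugation of $G$ into $\Mob(\Sc)$. Matsuzaki \cite{Mat1} constructed the Teichm\"uller space of $\Diff_+^{1+\alpha}(\Sc)$ with such conjugation problems in view. In \cite{Mat2} he found the fixed point, for $\alpha>1/2$, as a circumcenter for the Weil--Petersson metric.

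That metric is available only on a small part of $T$. On the $2$-sphere, Sullivan \cite{Sul} and Tukia \cite{Tu1} average conformal structures pointwise, and their argument applies to cocycles as well as to groups. The circle has no such pointwise structure. Markovic \cite{Mar} proved that every uniformly quasisymmetric group is quasisymmetrically conjugate into $\Mob(\Sc)$, building on the convergence group theorem \cite{Tu2,Gab,CJ}. His proof uses the structure of the group and does not provide an averaging procedure.

In this paper, we construct such a procedure on all of $T$. A geodesic current $\kappa$ is a Radon measure on the space of geodesics of the disk $\D$. We call $\kappa$ {\it balanced} if
\begin{equation}\label{bal}
\int D_V\,d\kappa=0,\qquad D_V(a,b)=V'(a)+V'(b)-2\,\frac{V(a)-V(b)}{a-b},
\end{equation}
for every smooth vector field $V$ on $\Sc$. This is the equation for a critical point of the length of $\kappa$, and it makes sense although the length is infinite. Quasi-Liouville currents and uniform families of them are defined in Section \ref{2}; they may be singular or have atoms. In Sections \ref{3} and \ref{4}, we prove the following.

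\begin{theorem}\label{th1}
For every quasi-Liouville current $\kappa$, there is $h\in\QS$, unique up to post-composition of a M\"obius transformation, such that $h_*\kappa$ is balanced. On a uniform family of currents, the maps $h$ are uniformly quasisymmetric, and the normalized map $h$ depends continuously on $\kappa$.
\end{theorem}

For a closed surface, the corresponding statement is the existence of a unique minimum of a length function. This is due to Kerckhoff \cite{Ke1}, and to Hensel and Sapir \cite{HS} for filling currents. Theorem \ref{th1} requires no group. Applied to averages of Liouville currents, it gives a $\QS$-equivariant barycenter on $T$ (Corollary \ref{bary}).

In Section \ref{5}, we attach currents to networks that are coarsely hyperbolic planes. In Section \ref{6}, we use them to solve the fixed point problem on the asymptotic Teichm\"uller space $AT(R)$.

\begin{theorem}\label{th2}
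Let $R$ be any hyperbolic Riemann surface and $G$ a countable group of quasiconformal mapping classes of $R$. Then $G$ has a fixed point in $AT(R)$ if and only if it has a bounded orbit there.
\end{theorem}

Fujikawa and Matsuzaki \cite{FM} proved this asymptotic Nielsen realization theorem for finite subgroups of the asymptotic modular group when $R$ has bounded geometry. For $R=\D$, we have $AT(R)=\Sym\backslash\QS$, where $\Sym$ is the group of symmetric homeomorphisms \cite{GS}. Theorem \ref{th2} then characterizes the countable groups that are quasisymmetrically conjugate into $\Sym$. We do not treat uncountable $G$. The same construction gives the one-dimensional Sullivan--Tukia theorem for cocycles.

\begin{theorem}\label{th3}
Let a countable group $G$ act nonsingularly on a standard probability space $\Omega$, and let $f:G\times\Omega\to\QS$ be a measurable cocycle with uniformly quasisymmetric values. Then there is a measurable, uniformly quasisymmetric family $h_\omega$ such that $h_{g\omega}\circ f(g,\omega)\circ h_\omega^{-1}\in\Mob(\Sc)$ for all $g$ and almost all $\omega$. If $\Omega$ is a point, $G$ need not be countable.
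\end{theorem}

The last assertion is Markovic's theorem; our proof does not use the convergence group theorem. Combined with the rigidity theorem of \cite{Mat2}, it gives a criterion for conjugation in $\Diff_+^{1+\alpha}(\Sc)$ for every $\alpha\in(0,1)$ (Theorem \ref{holder}).

The uniqueness in Theorem \ref{th1} rests on Kerckhoff's observation that an earthquake turns all geodesics crossing one of its leaves in the same direction. In Section \ref{7}, we prove a nonlinear form of this monotonicity. Let $E_\lambda$ denote the left earthquake along a measured lamination $\lambda$ on a closed surface $S$ of genus at least $2$.

\begin{theorem}\label{th4}
If $\lambda$ and $\mu$ fill $S$, then $E_\mu\circ E_\lambda$ has exactly one fixed point in $T(S)$. Equivalently, there is exactly one globally hyperbolic maximal anti-de Sitter structure on $S\times\R$ whose convex core has the upper and lower bending laminations $\lambda/2$ and $\mu/2$.
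\end{theorem}

This was conjectured by Mess \cite{Me}, to whom the equivalence is due. Bonsante and Schlenker \cite{BS} proved the existence, and the uniqueness for small laminations. Our contribution is the uniqueness in general.

\section{The universal Teichm\"uller space and geodesic currents}\label{2}

We identify $\Sc$ with $\R\cup\{\infty\}$ by a M\"obius transformation when convenient. Let $\Theta$ be the space of positively ordered triples of points of $\Sc$, with base point $o=(1,i,-1)$. The group $\Mob(\Sc)$ acts simply transitively on $\Theta$, and there is an equivariant projection $p:\Theta\to\D$. We fix an invariant Riemannian distance $d$ for which $p$ is a Riemannian submersion onto the hyperbolic plane. Balls in $\Theta$ are denoted by $U(z,r)$.

A map is {\it normalized} if it fixes $o$. For $f\in\QS$ and $z\in\Theta$, we set
$$
f^z=A_{f(z)}^{-1}\circ f\circ A_z,
$$
where $A_z$ is the M\"obius transformation with $A_z(o)=z$. A family is {\it uniformly quasisymmetric} if its members have $K$-quasiconformal extensions for a common $K$. The maps $f^z$ then form a relatively compact subset of $\QS$ for uniform convergence. Hence the family and its inverses act on $(\Theta,d)$ with a common modulus of continuity, finite at every distance.

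For $a,b,c,d$ in cyclic order, the {\it box} $B=[a,b]\times[c,d]$ is the set of geodesics joining these two arcs. We set $B^\perp=[b,c]\times[d,a]$. The Liouville current $L=da\,db/(a-b)^2$ satisfies
$$
L(B)=\log\frac{(c-a)(d-b)}{(c-b)(d-a)},\qquad e^{-L(B)}+e^{-L(B^\perp)}=1
$$
(see \cite{Bo}). A family of orientation-preserving homeomorphisms $f$ is uniformly quasisymmetric if and only if $L(fB)$ is uniformly bounded for $L(B)\le1$.

\begin{definition}
A current $\kappa$ is {\it bounded} if $\sup_{L(B)\le1}\kappa(B)<\infty$. It is {\it quasi-Liouville} if, in addition, $\inf_{L(B)\ge t}\kappa(B)>0$ for every $t>0$. A family is {\it uniform} if these bounds hold uniformly.
\end{definition}

A uniform family is relatively compact in the weak topology. Its closed convex hull, and its image under a uniformly quasisymmetric family, are again uniform. By subdividing boxes, we see that $\kappa(B)\to\infty$ uniformly as $L(B)\to\infty$. The geodesics whose endpoints are at distance comparable to $r$ are covered by $O(1/r)$ boxes with $L\le1$. Hence a bounded current satisfies
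\begin{equation}\label{tail}
\int_{|a-b|\le r}|a-b|^2\,d\kappa\le Cr\sup_{L(B)\le1}\kappa(B).
\end{equation}

The function $D_V$ in \eqref{bal} is the first variation of
$$
\log\frac{h'(a)h'(b)(a-b)^2}{(h(a)-h(b))^2}
$$
at $h=\id$ in the direction $V$. It is therefore independent of the M\"obius coordinate, vanishes for M\"obius fields, and is $O(|a-b|^2)$. By \eqref{tail}, condition \eqref{bal} makes sense for bounded currents and passes to uniformly bounded limits. The current $L$ is balanced, because it is rotation invariant and the rotation average of $V$ is a M\"obius field.

\begin{lemma}\label{leaf}
If $h\in\QS$ is not M\"obius, then after composition with M\"obius transformations on both sides, $h$ fixes $0$ and $\infty$ and $h(x)\ge x$ on $\R$. Any such $h$ satisfies $M^{-1}\le h(x)/x\le M$, where $M$ is its quasisymmetry constant on $\R$.
\end{lemma}

\begin{proof}
By Thurston's theorem \cite{Th}, $h$ is the boundary map of a left earthquake, and also of a right one. Normalize the earthquake to be the identity on a leaf $(0,\infty)$. It then moves all boundary points in the same direction, and we choose left or right so that this direction is positive. For $x>0$, we have $|h(-x)|\le x\le h(x)\le M|h(-x)|$.
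\end{proof}

\section{Uniqueness of the balanced parametrization}\label{3}

\begin{theorem}\label{unique}
Let $\kappa$ be a quasi-Liouville current and $h\in\QS$. If $\kappa$ and $h_*\kappa$ are both balanced, then $h\in\Mob(\Sc)$.
\end{theorem}

\begin{proof}
Suppose not, and normalize $h$ by Lemma \ref{leaf}. For $a<0<b$, let $c(a,b)=(b-|a|)/(b+|a|)$. This is the cosine of the angle between the geodesics $(a,b)$ and $(0,\infty)$. Since $h$ does not decrease $b/|a|$,
$$
\gamma(a,b)=c(h(a),h(b))-c(a,b)\ge0.
$$
We set $\gamma=0$ on all other geodesics.

Fix a smooth function $W$ with $W(x)=0$ for $x\le1$ and $W(x)=x$ for $x\ge2$. Put $W_r(x)=rW(x/r)$ and $s=\max(|a|,|b|)$, and define
$$
e_r(a,b)=D_{W_r}(h(a),h(b))-D_{W_r}(a,b)+\gamma(a,b)1_{\{s>r\}}.
$$
An endpoint at $\infty$ is read as the limit at $+\infty$. The field $W_r-W_{r'}$ is smooth with compact support in $(0,\infty)$. Applying \eqref{bal} to it for both currents, we obtain
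\begin{equation}\label{drift}
\int_{\{r<s\le r'\}}\gamma\,d\kappa=\int e_r\,d\kappa-\int e_{r'}\,d\kappa\qquad(r<r').
\end{equation}

We claim that $\int|e_r|\,d\kappa$ is bounded, and that it tends to $0$ along any sequence of $r$ for which $h_r(x)=h(rx)/r$ tends to the identity. After rescaling, we may take $r=1$; the rescaled currents form a uniform family. If $s<1/M$, all terms of $e_1$ vanish. If $|a|,|b|>2M$, then $D_W$ equals $-c$ on geodesics crossing $(0,\infty)$ and $0$ on those lying on one side, so again $e_1=0$. Among the remaining geodesics, those near the diagonal have both endpoints in a fixed compact subset of $\R\setminus\{0\}$. Their contribution is uniformly small by \eqref{tail} for $\kappa$ and $h_*\kappa$. The others lie in a fixed compact set of geodesics. There $e_1$ is bounded, and it tends to $0$ uniformly as $h\to\id$. This proves the claim.

By \eqref{drift}, $\int\gamma\,d\kappa<\infty$. Let $r\to0$ or $r\to\infty$ along a sequence such that $h_r\to h_\infty$ and the rescaled currents converge. The limit current has full support. The integral of $\gamma$ over $\{r/\Lambda<s\le\Lambda r\}$ tends to $0$ for every $\Lambda>1$, so the function $\gamma$ of $h_\infty$ vanishes identically. This means that $h_\infty(b)/b=h_\infty(a)/a$ for all $a<0<b$. The left side is at least $1$ and the right side is at most $1$. Hence $h_\infty=\id$.

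Now the claim and \eqref{drift} give $\int\gamma\,d\kappa=0$. The same reasoning shows that $h=\id$, a contradiction.
\end{proof}

\section{Existence of the balanced parametrization}\label{4}

We solve a finite-dimensional problem and pass to the limit. The following lemma supplies the a priori bound.

\begin{lemma}\label{nolam}
A bounded balanced current $\xi$ whose support contains no two crossing geodesics is zero.
\end{lemma}

\begin{proof}
Otherwise we may assume that $(0,\infty)$ is in the support. Every geodesic of the support then has both endpoints in $[0,\infty]$ or both in $[-\infty,0]$. Let $u\in C_c^\infty(\R)$, let $v$ be a primitive of $u$, and put $V(x)=-x\,v(\log|x|)$. This odd field is linear near $0$ and near $\infty$, hence smooth on $\Sc$, and $V'''(x)=(u-u'')(\log|x|)/x^2$. For $0\le a<b\le\infty$, integration by parts gives
$$
D_V(a,b)=\int_a^bV'''(x)\frac{(x-a)(b-x)}{b-a}\,dx=\int(u-u'')(t)H_{a,b}(t)\,dt.
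$$
Here $H_{a,b}(t)=(x-a)(b-x)/(x(b-a))$ if $x=e^t\in(a,b)$, and $H_{a,b}(t)=0$ otherwise. The negative side is symmetric.

Let $H(t)=\int H_{a,b}(t)\,d\xi$, with the negative side reflected. This function is bounded. Indeed, by scaling it suffices to consider $t=0$, where $H_{a,b}(0)\le\min(1,b-a)$, and the geodesics with $a<1<b$ and $r/2<b-a\le r\le1/2$ lie in boundedly many boxes with $L\le1$. By \eqref{bal}, $H''=H$ in the sense of distributions. Hence $H=0$ almost everywhere, and $\xi=0$.
\end{proof}

Let $\kappa$ belong to a fixed uniform family. For $n\ge3$, divide $\Sc$ into $2^n$ equal half-open arcs $I_i$. For non-adjacent arcs, we set $w_{ij}=\kappa(I_i\times I_j)>0$. We have $\sum_jw_{ij}\le C$, because these boxes lie in one box with $L\le\log4$. Consider
$$
F(h)=\sum_{i<j}w_{ij}\,L\bigl((hI_i\times hI_j)^\perp\bigr).
$$
It depends only on the images of the $2^n$ vertices under the orientation-preserving homeomorphism $h$, modulo $\Mob(\Sc)$.

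If $F$ is bounded, all $L(hI_i\times hI_j)$ are bounded below. Then $L(B)$ and $L(B^\perp)$ are bounded below for every box $B$ whose corners are images of vertices. Thus $F$ is proper, and it has a minimizer $h_n$. The first variation of $-L(B^\perp)$ for $B=[a,b]\times[c,d]$ is
$$
D_V(B)=(d-a)(c-b)\,V[a,b,c,d],
$$
where $V[a,b,c,d]$ is the third divided difference. This extends continuously to degenerate boxes, with value $D_V(a,c)$ when $a=b$ and $c=d$. We obtain
\begin{equation}\label{disc}
\sum_{i<j}w_{ij}\,D_V(h_nI_i\times h_nI_j)=0.
\end{equation}
Let $\xi_n$ be the image under $h_n$ of the restriction of $\kappa$ to the union of the boxes $I_i\times I_j$. Set $M_n=\sup_{L(B)\le1}\xi_n(B)<\infty$.

\begin{lemma}\label{limit}
Suppose that $t_n\ge\max(M_n,1)$ and $\xi_n/t_n\to\xi$ along a sequence of such data. If $t_n\to\infty$, or if the lengths of the arcs $h_nI_i$ tend to $0$ uniformly, then $\xi$ is balanced.
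\end{lemma}

\begin{proof}
The boxes in \eqref{disc} with a side longer than $\delta$ have total weight at most $C/\delta$. In both cases, their weight divided by $t_n$ tends to $0$. If the union of the two sides has diameter in $(r/2,r]$, then either a side is longer than $r/8$ or the sides are at distance at least $r/4$. These boxes have total weight at most $Ct_n/r$, and $|D_V(B)|\le Cr^2$ on them. So the boxes of diameter at most $r$ contribute $O(rt_n)$ to \eqref{disc}. On the remaining boxes, $D_V(B)$ is uniformly close to the value of $D_V$ at any geodesic of $B$ when $\delta$ is small. Dividing \eqref{disc} by $t_n$ and using \eqref{tail}, we obtain \eqref{bal}.
\end{proof}

\begin{lemma}\label{apriori}
There is $M$, depending only on the uniform family, such that $M_n\le M$.
\end{lemma}

\begin{proof}
Suppose that $M_n\to\infty$ along a sequence, in which $\kappa$ may vary. After post-composition of M\"obius transformations, $\xi_n(B_0)\ge M_n/2$ for a fixed box with $L(B_0)=1$. A subsequence of $\xi_n/M_n$ converges to a nonzero bounded current, which is balanced by Lemma \ref{limit}. By Lemma \ref{nolam}, its support contains two crossing geodesics. So there is a box $B$ such that $\xi_n(B)$ and $\xi_n(B^\perp)$ both tend to $\infty$. However, one of $h_n^{-1}B$ and $(h_n^{-1}B)^\perp$ has Liouville measure at most $\log2$, and hence bounded $\kappa$-measure. This is a contradiction.
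\end{proof}

\noindent{\it Proof of Theorem \ref{th1}.}
We normalize $h_n$; note that $1,i,-1$ are vertices. Choose $C_0$ such that $L(B)>C_0$ implies $\kappa(B)>M$. For a fixed box, $\xi_n(h_nB)=\kappa(B)$ when $n$ is large. Hence
\begin{equation}\label{expand}
L(B)>C_0\ \Longrightarrow\ L(h_nB)>1\quad\text{for all large }n.
\end{equation}
By Helly's theorem, a subsequence of $h_n$ converges pointwise to a monotone map $h$.

Given $x\in\Sc$, let $J$ be a closed arc that joins two of the points $1,i,-1$ and avoids $x$. If $I$ is a sufficiently small arc around $x$, then $(I\times J)^\perp$ splits into any prescribed number of boxes with $L>C_0$. By \eqref{expand}, $L((h_nI\times J)^\perp)$ is as large as we wish, so $h_nI$ is short. Thus $h$ is continuous and the convergence is uniform.

Suppose that $h$ is constant on a maximal arc $[x,y]$. Fix $y'$ slightly beyond $y$, and take $B=[x,y-\delta]\times[y+\delta,y']$. For small $\delta$, we have $L(B)>C_0$ but $L(h_nB)\to0$, contrary to \eqref{expand}. Thus $h$ is a homeomorphism.

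By \eqref{expand}, $L(hB)<1$ implies $L(B)\le C_0$. So $h$ is quasisymmetric, with a constant depending only on the uniform family. Since $\xi_n\to h_*\kappa$, Lemma \ref{limit} shows that $h_*\kappa$ is balanced. Uniqueness is Theorem \ref{unique}. Continuity follows from compactness and uniqueness, because \eqref{bal} passes to limits.
\qed
\medskip

We call the normalized $h$ the {\it uniformizer} of $\kappa$ and denote it by $h_\kappa$. By uniqueness,
\begin{equation}\label{equiv}
h_{g_*\kappa}\circ g\circ h_\kappa^{-1}\in\Mob(\Sc)\qquad(g\in\QS).
\end{equation}

\begin{corollary}\label{bary}
Let $P$ be a probability measure on a bounded subset of $T$, Borel for uniform convergence of normalized representatives. Let $\mathrm{bar}(P)\in T$ be the class of the uniformizer of $\int(f^{-1})_*L\,dP([f])$. Then $\mathrm{bar}$ is $\QS$-equivariant, sends the point mass at $\tau$ to $\tau$, and is bounded on the measures supported in a given bounded set.
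\end{corollary}

\section{The geodesic current of a network}\label{5}

Averaging cannot produce an invariant current for a non-amenable group. We obtain currents instead from local data on $\Theta$, as traces of Dirichlet forms. This is the classical construction behind the Douglas integral and the Na\"\i m kernel; see \cite{BP} for its coarse version.

\begin{definition}
A {\it network} $N=(m,k)$ consists of a Radon measure $m$ on $\Theta$ and a uniformly continuous symmetric function $k:\Theta\times\Theta\to[0,1]$ such that, for some constants $r_0\ge1$ and $C$:
\begin{enumerate}
\item $m(U(z,1))\le C$ and $m(\overline U(z,r_0))\ge1/C$ for every $z$;
\item $k=1$ where $d\le5r_0$, and $k=0$ where $d\ge C$.
\end{enumerate}
A family is {\it uniform} if $r_0$, $C$, and the modulus of continuity of $k$ are common.
\end{definition}

A uniform family is relatively compact for weak convergence of $m$ and locally uniform convergence of $k$.

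\begin{proposition}\label{network}
Each network $N$ determines a quasi-Liouville current $\kappa_N$. On a uniform family, $\kappa_N$ is continuous in $N$ and ranges in a uniform family of currents. If $g\in\QS$ maps a network $N$ onto a network $N'$, then $g_*\kappa_N=\kappa_{N'}$.
\end{proposition}

\begin{proof}
Compactify $\Theta$ by $\Sc$ through $p$. A triple tends to $x\in\Sc$ exactly when two of its points do, so $\QS$ acts on $\overline\Theta=\Theta\cup\Sc$. We set
$$
E(u)=\iint k(z,z')(u(z)-u(z'))^2\,dm\,dm,\qquad
\cE(f)=\inf_{u\in C(\overline\Theta),\ u|_{\Sc}=f}E(u).
$$
The functions $f$ with $\cE(f)<\infty$ form a vector lattice on which $\cE$ is a quadratic form with $\cE(|f|)\le\cE(f)$. This lattice contains the smooth functions. Indeed, if $u_0$ is the pull-back of a smooth extension of $f$ to $\overline{\D}$, its differences on the support of $k$ are $O(e^{-d(o,z)})$, while volume grows like $e^{d(o,z)}$.

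If $f,f'\ge0$ have disjoint supports, then $\cE(f+f')\le\cE(f-f')$, that is, $\cE(f,f')\le0$. By the Riesz theorem, there is a unique current $\kappa_N$ such that
$$
\int f(a)f'(b)\,d\kappa_N=-\cE(f,f')
$$
for functions of finite energy with disjoint supports. This definition is natural, which proves the last assertion.

Next, we show that
\begin{equation}\label{poincare}
\Vert v\Vert_{L^2(m)}^2\le CE(v)\qquad(v\in L^2(m)).
\end{equation}
Take a maximal $r_0$-separated set $\{z_i\}$, and join $z_i$ to $z_j$ if $d(z_i,z_j)\le3r_0$. Let $v_i$ be the $m$-average of $v$ on $\overline U(z_i,r_0)$. By (1) and (2), $E(v)$ controls the sum of the variances on these balls, and also the sum of $|v_i-v_j|^2$ over the edges. The graph has bounded degree and is quasi-isometric to the hyperbolic plane. It is therefore non-amenable, and the latter sum controls $\sum v_i^2$ (see Sections 4 and 10 of \cite{Wo}). This gives \eqref{poincare}, uniformly on a uniform family.

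Let $f$ be smooth. By truncation and \eqref{poincare}, every competitor of finite energy lies in $u_0+L^2(m)$. On this affine space, $E$ has a unique minimizer $u$. It has a representative satisfying
\begin{equation}\label{harm}
u(z)\int k(z,z')\,dm(z')=\int k(z,z')u(z')\,dm(z')
\end{equation}
everywhere. Since $\Vert u-u_0\Vert_{L^2(m)}\le C$, this formula shows that $u$ is bounded and equicontinuous on the family, and that $u-u_0\to0$ at $\Sc$. Hence $\cE(f)=E(u)$.

Let $N_n\to N$. Testing with $u_0+v$ for $v\in C_c(\Theta)$ gives $\limsup\cE_n(f)\le\cE(f)$, as the tails of $E_n(u_0)$ are uniformly small. A locally uniform limit of the minimizers lies in $u_0+L^2(m)$, so $\liminf\cE_n(f)\ge\cE(f)$. Thus $\kappa_{N_n}\to\kappa_N$.

Finally, let $f,f'\ge0$ be nonzero smooth functions with disjoint supports, and let $u,u'$ be their minimizers. They are nonnegative by uniqueness, and then positive by \eqref{harm}. If $\cE(f,f')=0$, then $E(|u-u'|)\le\cE(f-f')=\cE(f+f')$. By uniqueness, $|u-u'|=u+u'$ almost everywhere, which is impossible. So $\kappa_N$ has full support. The M\"obius translates of a uniform family have compact closure. Hence continuity gives uniform upper and lower bounds for the mass of any fixed box, and so of all its translates.
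\end{proof}

\section{Fixed point theorems}\label{6}

An invariant function $k$ can be obtained by taking a supremum over the group. This does not work for $m$, whose translates may be mutually singular. We therefore recover a measure, up to a small error, from invariant functions. The argument adapts the packing construction of Haar measure, with weights chosen by a multiplicative update rule of the kind used for fractional packing problems.

Let $\varphi,\psi:\Theta\times\Theta\to[0,1]$ be uniformly continuous. We assume that $\varphi(z,z)=1$ and $\varphi=0$ where $d\ge\rho$, with $\rho\le1/4$. We also assume that $\psi=1$ where $d\le1$ and $\psi=0$ where $d\ge r_1$. For a bounded continuous function $w$ with positive infimum, we set
$$
\cM(w)=\Bigl\{m\Bigm|\int\varphi(z,\cdot)\,dm\le w(z)\text{ for all }z\Bigr\},\quad
\Phi_w(z)=\max_{m\in\cM(w)}\int\psi(z,\cdot)\,dm.
$$
The set $\cM(w)$ of positive measures is compact, and $\Phi_w$ is uniformly continuous. Choose a constant $w_0>0$ so small that each $m\in\cM(w_0)$ gives mass at most $2$ to every ball of radius $1/4$. Choose $n$ with $(3/2)^nw_0\ge1$. These choices depend only on the modulus of continuity of $\varphi$. Define
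\begin{equation}\label{update}
w_{l+1}=w_l\bigl(1+(1-\Phi_{w_l})_+\bigr),\qquad w=w_n.
\end{equation}
We write $\osc_\rho u=\sup_{d(z,z')\le\rho}|u(z)-u(z')|$.

\begin{lemma}\label{measure}
If $\rho$ is small in terms of $r_1$, there is a measure $m$ with the following properties:
\begin{enumerate}
\item $m\in\cM((1+C\rho)w)$;
\item $\int u\,dm'\le\int u\,dm+C_r\osc_\rho u$ for every $m'\in\cM(w)$ and every continuous $u:\Theta\to[0,1]$ supported in a ball of radius $r$;
\item $m(U(z,1))\le C$ and $m(U(z,r_1+2))\ge1/4$ for every $z$.
\end{enumerate}
Here $C$ is absolute and $C_r$ depends only on $r$. If $\varphi$ and $\psi$ are invariant under a Fuchsian group, $m$ can be chosen invariant.
\end{lemma}

\begin{proof}
Let $U=U(z,1/4)$. We show by induction that $m'(U)\le2$ for $m'\in\cM(w_l)$. Let $m'\in\cM(w_{l+1})$. If $w_{l+1}=w_l$ on $U(z,1/2)$, then $m'|_U\in\cM(w_l)$. Otherwise $\Phi_{w_l}(z')<1$ for some $z'\in U(z,1/2)$. Since $m'/2\in\cM(w_l)$ and $\psi(z',\cdot)=1$ on $U$, we again have $m'(U)\le2$.

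Moreover, some $m'\in\cM(w)$ gives mass at least $1/2$ to $U(z,r_1+1)$. If not, then $\Phi_{w_l}<1/2$ on $U(z,1)$ for all $l\le n$. So $w\ge1$ there, and the unit point mass at $z$ belongs to $\cM(w)$, a contradiction.

Let $\chi_x(z)=\chi(d(x,z))$, where $\chi\ge0$ is Lipschitz, supported in $[0,1]$, and $\int\chi_x(z)\,dx=1$. Choose $m_x\in\cM(w)$ maximizing $\int\chi_x\,dm_x$, measurably in $x$. A Fuchsian group acts freely and properly on $\Theta$, so the choice can be made equivariant. We set $m=\int\chi_xm_x\,dx$. Since $\osc_\rho\chi_x\le C\rho$, (1) holds.

For $m'$ and $u$ as in (2), the measure $um'+(1-u)m_x$ belongs to $\cM((1+2\osc_\rho u)w)$. The maximality of $m_x$ yields
$$
\int\chi_xu\,dm'\le\int\chi_xu\,dm_x+2\osc_\rho u\int\chi_x\,dm_x.
$$
Integrating over the points $x$ within distance $1$ of the support of $u$, we obtain (2). Finally, (3) follows from (1), (2), and the first two paragraphs.
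\end{proof}

\noindent{\it Proof of Theorem \ref{th3}.}
For a continuous, compactly supported $F:[0,\infty)\to[0,1]$, we set
$$
F^\sharp_\omega(z,z')=\sup_{g\in G}F\bigl(d(f(g,\omega)z,f(g,\omega)z')\bigr).
$$
These functions are equicontinuous and dominate $F\circ d$. They vanish beyond a distance that depends only on $F$ and the quasisymmetry bound, and that tends to $0$ as the support of $F$ shrinks to $0$. The cocycle identity shows that $f(g,\omega)$ carries $F_\omega^\sharp$ to $F_{g\omega}^\sharp$.

We choose $\psi_\omega$ of this form, which fixes $r_1$. Next we choose $k_\omega$ of this form, with $r_0=r_1+2$, and finally $\varphi_\omega$ for a given $\rho$. Then $f(g,\omega)$ carries $\cM(w_\omega)$ to $\cM(w_{g\omega})$. Let $m_\omega^\rho$ be given by Lemma \ref{measure}, with the maximizers selected measurably in $(\omega,x)$. By (1) and (2), applied in both directions,
$$
\int u\circ f(g,\omega)\,dm^\rho_\omega-\int u\,dm^\rho_{g\omega}\to0\qquad(\rho\to0)
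$$
uniformly in $\omega$, for every $u\in C_c(\Theta)$.

Take a weak-$*$ limit $m_\omega$ of these bounded measure-valued functions on $\Omega$. As the action is nonsingular, $f(g,\omega)_*m_\omega=m_{g\omega}$ almost everywhere. By (3), the networks $N_\omega=(m_\omega,k_\omega)$ form a uniform family. Proposition \ref{network} and \eqref{equiv} show that the uniformizers of $\kappa_{N_\omega}$ have the required property. Countability was used only for measurability and null sets.
\qed
\medskip

Now let $R=\D/\Gamma$. The Teichm\"uller space $T(R)$ consists of the classes $[f]\in T$ with $f\Gamma f^{-1}\subset\Mob(\Sc)$. Mapping classes are represented by elements of the normalizer of $\Gamma$ in $\QS$. The phrase {\it at infinity} will mean that $z$ leaves every compact subset of $\Theta/\Gamma$.

Two points $[f]$ and $[f']$ define the same point of $AT(R)$ if and only if $f^z-f'^z\to0$ uniformly at infinity. Indeed, an equivariant extension of $f'\circ f^{-1}$ that is asymptotically conformal on the quotient gives this convergence by compactness. Conversely, this convergence makes the barycentric extension \cite{DE} asymptotically conformal (see \cite{EMS}). The metric on $AT(R)$ is the quotient of the Teichm\"uller metric \cite{EGL}.

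\medskip
\noindent{\it Proof of Theorem \ref{th2}.}
The action is isometric, so only sufficiency needs proof. We may assume that $R$ is noncompact. By hypothesis, there are uniformly quasisymmetric maps $f_g$ $(g\in G)$, with $f_e=\id$, such that $[f_g]\in T(R)$ is asymptotically equivalent to $[g]$. Then $f_g\circ s$ is asymptotically equivalent to $f_{gs}$ for all $g,s\in G$. Fix a proper length function $|g|$ on $G$.

We call a $\Gamma$-invariant function $\sigma:\Theta\to[1,\infty)$ {\it slow} if it is $1$-Lipschitz and if, at infinity, $\sigma\to\infty$, its oscillation on unit balls tends to $0$, and $\sigma\circ s-\sigma\to0$ for each $s\in G$. Slow functions exist with arbitrarily slow growth and arbitrarily small Lipschitz constant. To see this, let $\delta$ be the distance from a base point of $\Theta/\Gamma$. Choose rapidly increasing $t_j$ such that every $s$ with $|s|\le j$ maps $\{\delta\le t_j\}$ into $\{\delta<t_{j+1}\}$. Then let $\sigma=\log(e+j)$ at $\delta=t_j$ and interpolate linearly.

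For $F$ as above, we now set
$$
F^\sharp(z,z')=\sup_{g\in G}\,(1-|g|/\sigma(z))_+\,F(d(f_gz,f_gz')).
$$
This is $\Gamma$-invariant and has the same continuity and support properties as before. We take $\sigma$ so slow that, for each $s\in G$,
$$
d(f_gsz,f_gsz')-d(f_{gs}z,f_{gs}z')\to0
$$
at infinity, uniformly for $|g|\le\sigma(z)+|s|+1$ and bounded $d(z,z')$. Replacing $g$ by $gs$ changes the weight by $o(1)$. Hence
\begin{equation}\label{almost}
F^\sharp(sz,sz')-F^\sharp(z,z')\to0\quad\text{at infinity, uniformly in }z'.
\end{equation}
We choose $\psi$, $k$, and $\varphi$ as in the preceding proof, and symmetrize $k$.

We claim that $w_l\circ s/w_l\to1$ at infinity. Assume this for $l$. By \eqref{almost}, if a measure in $\cM(w_l)$ is restricted to a ball of fixed radius about $z$, its image under $s$ lies in $\cM((1+o(1))w_l)$ as $z$ tends to infinity. The same holds for $s^{-1}$. So $\Phi_{w_l}\circ s-\Phi_{w_l}\to0$, and the claim follows from \eqref{update}.

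Let $m^\rho$ be the $\Gamma$-invariant measure of Lemma \ref{measure}. The last observation, with (1) and (2), gives
\begin{equation}\label{almost2}
\Bigl|\int u\circ s\,dm^\rho-\int u\,dm^\rho\Bigr|
\le C_{r,s}\bigl(\rho+\osc_\rho u+\osc_\rho(u\circ s)\bigr)+o(1)
\end{equation}
for $u:\Theta\to[0,1]$ supported in $U(z,r)$. Here $o(1)$ tends to $0$ at infinity, for fixed $\rho$, $r$, and $s$, uniformly in $u$.

Take small $\rho_j\to0$. Choose a second slow function $\sigma'$ such that the term $o(1)$ for $\rho_j$ is at most $1/j$ whenever $\sigma'(z)\ge j-2$ and $r,|s|\le j$, at least for $j\ge4$. We set
$$
m=\sum_{j\ge1}(1-|\sigma'-j|)_+\,m^{\rho_j}.
$$
If the Lipschitz constant of $\sigma'$ is small, $N=(m,k)$ is a $\Gamma$-invariant network. Let $\kappa=\kappa_N$ and $h=h_\kappa$. By \eqref{equiv}, $[h]\in T(R)$.

Fix $s\in G$ and a sequence $z_n$ tending to infinity. After passing to a subsequence, $s^{z_n}\to s_\infty$, and the images of $N$ under $A_{z_n}^{-1}$ and $A_{sz_n}^{-1}$ converge to networks $N'$ and $N''$. By \eqref{almost} and \eqref{almost2}, $s_\infty$ maps $N'$ onto $N''$. Proposition \ref{network} shows that
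$$
(A_{z_n}^{-1})_*\kappa\to\kappa_{N'},\qquad
(A_{z_n}^{-1}\circ s^{-1})_*\kappa\to(s_\infty^{-1})_*\kappa_{N''}=\kappa_{N'}.
$$
The uniformizers of these two sequences of currents are $h^{z_n}$ and $(h\circ s)^{z_n}$. By Theorem \ref{th1}, they have the same limit. Thus $[h\circ s]$ and $[h]$ define the same point of $AT(R)$.
\qed
\medskip

We return to circle diffeomorphisms. From the results above, the next theorem needs only the case of Theorem \ref{th3} due to Markovic.

\begin{theorem}\label{holder}
Let $0<\alpha<1$, and let $G\subset\Diff_+^{1+\alpha}(\Sc)$ be infinite and non-abelian. Then $G$ is conjugate into $\Mob(\Sc)$ by an element of $\Diff_+^{1+\alpha}(\Sc)$ if and only if $G$ is uniformly quasisymmetric and, for every $\varepsilon>0$, each of the sets $\{z\mid\Vert g^z-\id\Vert_\infty>\varepsilon\}$ $(g\in G)$ is covered by a number of unit balls independent of $g$.
\end{theorem}

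\begin{proof}
If $g=f\gamma f^{-1}$ with $\gamma$ M\"obius and $f$ a fixed diffeomorphism, then $g^z$ is close to the identity unless $z$ or $g(z)$ lies in a fixed ball. This proves necessity.

Conversely, write $G=f\Gamma f^{-1}$ with $f\in\QS$ and $\Gamma\subset\Mob(\Sc)$. Let $\beta$ be the Bers embedding, $q=\beta([f])$, and $B_0$ the space of bounded holomorphic quadratic differentials on the exterior disk that vanish at the boundary. We use that $\beta$ is continuous from uniform convergence of normalized, uniformly quasisymmetric maps to locally uniform convergence. Since $\gamma^*q=\beta([g\circ f])$ for $g=f\gamma f^{-1}$, the hyperbolic norm of $\gamma^*q-q$ is at most $\varepsilon$ outside a number of unit disks independent of $\gamma$. Pointwise limits of these differentials have the same property. So they form a relatively weakly compact subset of $B_0$.

By the Ryll-Nardzewski theorem, there is a $\Gamma$-invariant $q_0\in q+B_0$. As $\Gamma$ is non-abelian, it contains a divergent sequence $\gamma_n$, and $\gamma_n^*q\to q_0$ pointwise. Hence $q_0=\beta([f_0])$ for some $f_0\in\QS$ that conjugates $\Gamma$ into $\Mob(\Sc)$. Since $q-q_0\in B_0$, the maps $f^z$ and $f_0^z$ have the same limits as $z\to\Sc$, so $f\circ f_0^{-1}\in\Sym$. An infinite non-abelian M\"obius group contains a hyperbolic element. By Theorem 4.1 of \cite{Mat2}, a symmetric homeomorphism conjugating such a group into $\Diff_+^{1+\alpha}(\Sc)$ belongs to $\Diff_+^{1+\alpha}(\Sc)$.
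\end{proof}

\section{Fixed points of compositions of earthquakes}\label{7}

Let $S$ be a closed oriented surface of genus at least $2$. We write $\ell_\lambda$ for the length function of a measured lamination $\lambda$, and $E_{-\lambda}=E_\lambda^{-1}$ for the right earthquake. Two laminations {\it fill} $S$ if $i(\lambda,\nu)+i(\mu,\nu)>0$ for every $\nu\ne0$. We use the following facts from \cite{Ke1,Ke2,Wol}.

Any two points of $T(S)$ are joined by a left earthquake. Weighted simple closed curves are dense among measured laminations. The quantities $E_\lambda X$, $\ell_\lambda(X)$, and $\frac{d}{dt}\ell_\lambda(E_{t\nu}X)$ are jointly continuous. The function $t\mapsto\ell_\lambda(E_{t\nu}X)$ is convex, and strictly convex if $i(\lambda,\nu)>0$. Finally,
\begin{equation}\label{recip}
\frac{d}{ds}\Big|_{s=0}\ell_\nu(E_{s\lambda}X)=-\frac{d}{dt}\Big|_{t=0}\ell_\lambda(E_{t\nu}X).
\end{equation}

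\begin{proposition}\label{monotone}
Let $X_t=E_{t\nu}X$ and $\Delta=\bigl[\frac{d}{dt}\ell_\lambda(X_t)\bigr]_{t=0}^{t=1}\ge0$. There is $c>0$, locally uniform in $(X,\lambda,\nu)$, such that
$$
\ell_\nu(E_\lambda X_1)-\ell_\nu(E_\lambda X_0)\le-c\Delta,\qquad
\ell_\nu(E_{-\lambda}X_1)-\ell_\nu(E_{-\lambda}X_0)\ge c\Delta.
$$
\end{proposition}

\begin{proof}
By continuity, it suffices to treat weighted simple closed curves, provided that $c$ is locally uniform. We may assume that they intersect, as otherwise all terms vanish. Let $w$ be the weight of $\lambda$, which is locally bounded. Set $F(s,t)=\ell_\nu(E_{s\lambda}X_t)$ for $|s|\le1$ and $0\le t\le1$.

In the universal cover of $X_t$, let $l$ be a lift of the curve of $\nu$ and $A$ the primitive deck transformation with axis $l$. We normalize the earthquakes along $\nu$ to be the identity on a stratum adjacent to $l$. Then $A$ does not depend on $t$, and all boundary points move in the same direction as $t$ increases.

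Let $l_1,\dots,l_n$ be the lifts of the curve of $\lambda$ that cross a fundamental segment of $l$, in order. The holonomy of the curve of $\nu$ in $E_{s\lambda}X_t$ is
$$
T_1T_2\cdots T_nA,
$$
where $T_j$ is the translation by $\sigma=sw$ along $l_j$. All the $l_j$ are oriented to cross $l$ in the same direction. The derivative of the translation length with respect to $t$ is a sum of $n$ terms, the $j$-th of which comes from the motion of the endpoints of $l_j$.

To compute this term, we permute the product cyclically to $H=T_j\cdots T_nAT_1\cdots T_{j-1}$, and choose the coordinate with $T_j(x)=e^\sigma x$. The velocities of the endpoints $0$ and $\infty$ are those of fields $u\,\partial_x$ and $u'x^2\partial_x$. Here $u$ and $u'$ do not depend on $s$, and they have a common weak sign independent of $j$. Conjugating $T_j$ by the flows of these fields gives
$$
\dot T_jT_j^{-1}=\bigl((1-e^\sigma)u+(1-e^{-\sigma})u'x^2\bigr)\partial_x.
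$$
Let $y_+$ and $y_-$ be the attracting and repelling fixed points of $H$. Left multiplication of $H$ by the flow of $(z_0+z_2x^2)\partial_x$ changes its translation length at the rate $2(z_0+z_2y_+y_-)/(y_+-y_-)$.

The points $y_\pm=y_\pm(s)$ are the images of the endpoints of $l$ under the earthquake along $s\lambda$, normalized to be the identity on the stratum just before $l_j$. In particular, $y_+y_-<0$, and the sign of $y_+-y_-$ does not depend on $j$ or $s$. The $j$-th term is therefore
\begin{equation}\label{term}
-2\,\frac{(e^\sigma-1)u+(1-e^{-\sigma})u'\,|y_+y_-|}{y_+-y_-}.
\end{equation}
After division by $s$, all these terms have the same weak sign.

The normalized earthquake fixes $0$ and $\infty$ and moves all boundary points in one direction. Its quasisymmetry constant is controlled by the Teichm\"uller distance between $X_t$ and $E_{s\lambda}X_t$, which is locally bounded. By Lemma \ref{leaf}, $y_\pm(s)/y_\pm(0)$ is bounded above and below by positive constants. Hence \eqref{term} divided by $s$ is comparable to its limit as $s\to0$. Summing over $j$, we find that $\partial_tF(s,t)/s$ and $\partial_s\partial_tF(0,t)$ have the same sign and are comparable. By \eqref{recip},
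$$
\partial_s\partial_tF(0,t)=-\frac{d^2}{dt^2}\ell_\lambda(X_t)\le0.
$$
Integration over $0\le t\le1$, for $s=1$ and $s=-1$, gives the two inequalities.
\end{proof}

\noindent{\it Proof of Theorem \ref{th4}.}
A fixed point exists by \cite{BS}. Suppose that $X\ne X'$ are both fixed, so that $E_\lambda X=E_{-\mu}X=Y$ and $E_\lambda X'=E_{-\mu}X'=Y'$. Write $X'=E_\nu X$ with $\nu\ne0$. Applying Proposition \ref{monotone} to $\lambda$ and to $\mu$, we obtain
$$
c\Delta_\mu\le\ell_\nu(Y')-\ell_\nu(Y)\le-c\Delta_\lambda.
$$
Both $\Delta_\lambda$ and $\Delta_\mu$ are nonnegative. Since $\lambda$ and $\mu$ fill $S$, at least one of them is positive. This is a contradiction.
\qed

\end{document}
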